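\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,framed}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]
\def\R{{\mathbb R}}\def\T{{\mathbb T}}\def\N{{\mathbb N}}\def\Z{{\mathbb Z}}
\def\cC{{\mathcal C}}\def\cF{{\mathcal F}}\def\cK{{\mathcal K}}\def\cT{{\mathcal T}}
\def\ep{\varepsilon}\def\vt{\vartheta}\def\ha{\widehat a}\def\bx{\langle x\rangle}
\let\d=\partial
\def\div{\mathop{\rm div}\nolimits}
\def\Re{\mathop{\rm Re}\nolimits}

\begin{document}
\title[Blow-up of density patches]{Finite-time blow-up of $C^k$ density patches\\ in unforced two-dimensional viscous flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Lions' density patch problem for the two-dimensional inhomogeneous incompressible Navier--Stokes equations with density-dependent viscosity and no external force. For every $k$ and every sufficiently small nonzero viscosity contrast, we prove that some patch of class $C^k$ loses its regularity in finite time. The initial velocity is $C^k$ on each side of the interface, its energy is arbitrarily small, and the two densities are arbitrary. Consequently, the constant laws are the only continuous positive viscosity laws for which all $C^k$ patches stay regular. The mechanism is an amplification of the strain across scales which is quadratic in the contrast.
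\end{abstract}
\maketitle

\section{Introduction}

A mixture of immiscible incompressible fluids on the torus $\T^2=(\R/2\pi\Z)^2$ is described by the system
$$\begin{array}{l}
\rho_t+u\cdot\nabla\rho=0,\\[1ex]
\rho(u_t+u\cdot\nabla u)-\div(2\mu(\rho)Du)+\nabla P=0,\\[1ex]
\div u=0.
\end{array}\leqno(INS)$$
Here $\rho$, $u$ and $P$ are the density, velocity and pressure, $Du$ is the symmetric part of $\nabla u$, and the viscosity law $\mu$ is continuous and positive. P.-L. Lions \cite{PLL} constructed global weak solutions. He asked whether they are regular in dimension two (pages 31--32), and whether the boundary of a patch of density keeps its regularity (page 34). We study the second question for two fluids:
\begin{equation}\label{patch}
\rho(t)=\rho_1 1_{\Omega_t}+\rho_2 1_{\T^2\setminus\Omega_t},\qquad\rho_1,\rho_2>0,\qquad\mu_i:=\mu(\rho_i).
\end{equation}

If the viscosity is constant, the answer is positive. After the works \cite{DZ,GG1,LZ}, Danchin and Mucha \cite{DM} proved that for any bounded nonnegative density and any $H^1$ velocity there is a unique global solution, that it satisfies
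\begin{equation}\label{lip}
\int_0^T\|\nabla u\|_\infty\,dt<\infty\quad\hbox{for all }T>0,
\end{equation}
and that $C^{1,\gamma}$ interfaces persist. Velocities of critical regularity have been treated since then, see \cite{HSWZ,SV,V}.

If the viscosity varies, the following results are known.
\begin{itemize}
\item \emph{Local theory.} The two-fluid problem is locally well posed for any contrast, see \cite{SSZ} and the references therein.
\item \emph{Global Sobolev bounds.} If the relative oscillation of $\mu(\rho_0)$ is small, $H^1$ regularity of the velocity persists (Desjardins \cite{Des}). This does not give \eqref{lip}.
\item \emph{Global regularity of patches under a smallness condition.} Paicu and Zhang \cite{PZ} obtained \eqref{lip} and the persistence of Sobolev interfaces when the contrast is below a threshold depending on the data. For small contrast and $C^{1,\gamma}$ interfaces, see Gancedo and Garc\'ia-Ju\'arez \cite{GG2}, and \cite{GGL}. Liao and Zimmermann \cite{LZi} allow large jumps, under a smallness condition on the data.
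\end{itemize}

In view of \cite{DM,Des}, one might expect that sufficiently smooth patches stay regular, at least if the contrast is below some fixed constant. We show that this is false. No finite amount of smoothness prevents blow-up, even when both the contrast and the energy are small. The singularity is not caused by a force, a solid boundary or vacuum.

We borrow from the study of perfect fluids the idea that the strain at a hyperbolic point can be built up by contributions from many scales (Kiselev and \v Sver\'ak \cite{KS}), and that of a cascade of widely separated structures, each driving the next (C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}). The initial curve is selected by a variant of the Lyapunov--Perron construction of stable manifolds. Our estimates of material derivatives follow \cite{Des,Hoff,PZ}.

\medbreak
Points are written $z=(x,y)=x+iy$. We set $J:={\rm diag}(-1,1)$, $D_t:=\d_t+u\cdot\nabla$ and $u^{(j)}:=D_t^ju$. The $L_p(\T^2)$ norm is $\|\cdot\|_p$, and
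$$\|F\|_{p,s}:=\Bigl(\frac1{|B_s|}\int_{B_s}|F|^p\Bigr)^{1/p},\qquad B_s:=\{|z|<s\}.$$
A set or a vector field is \emph{symmetric} if it is invariant under the reflection $x\mapsto-x$.

Section 2 states the results and describes the proof. Section 3 contains the a priori estimates, and Section 4 the construction. The local theory and two technical lemmas are proved in the appendix.

\section{Results}

Let $k\geq2$ be an integer. We call a solution of the form \eqref{patch} \emph{$k$-regular} on $[0,T)$ if, on every compact subinterval, $\d\Omega_t$ is a Jordan curve bounded in $C^{k,1/2}$, and $u$ is Lipschitz and bounded in $C^{k,1/2}$ on the closure of each phase. A family of curves is \emph{uniformly $C^{1,\gamma}$} if, in discs of a fixed radius centered on them, the curves are graphs with bounded $C^{1,\gamma}$ norms.

\begin{framed}
\begin{thm}\label{main}
For every $k\geq2$ there exists $\ep_k>0$ with the following property. Let $\rho_1,\rho_2,\mu_1,\mu_2$ and $\alpha$ be positive numbers with
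$$0<|\mu_1/\mu_2-1|\leq\ep_k.$$
Then there exist $T^*<\infty$ and a $k$-regular solution of $(INS)$, \eqref{patch} on $[0,T^*)$ such that $\|u(0)\|_2+{\rm diam}\,\Omega_0\leq\alpha$ and
$$\int_0^{T^*}\|\nabla u\|_\infty\,dt=\infty.$$
There is no $\gamma>0$ for which the curves $\d\Omega_t$, $t<T^*$, are uniformly $C^{1,\gamma}$.
\end{thm}
\end{framed}

This determines the viscosity laws for which Lions' question has a positive answer in a class of finite regularity.

\begin{framed}
\begin{cor}
Let $\mu:(0,\infty)\to(0,\infty)$ be continuous, $k\geq2$ and $0<\gamma<1$. The following are equivalent.
\begin{enumerate}
\item The function $\mu$ is constant.
\item For all $\rho_1,\rho_2>0$ and $T<\infty$, the interfaces of every $k$-regular solution on $[0,T)$ are uniformly $C^{1,\gamma}$.
\end{enumerate}
\end{cor}
\end{framed}
\begin{proof}
If $\mu$ is constant then $\nabla u\in L_1(0,T;C^{0,\gamma})$, by Theorem 2.1 of \cite{DM} and the proof of Corollary 2.1 there. This gives (2). If $\mu$ is not constant, continuity provides $\rho_1,\rho_2$ to which Theorem \ref{main} applies.
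\end{proof}

\begin{rmk}
The proof is indirect. We define a compact family of patches and show that they cannot all stay regular, so we do not identify the shape of the first singularity. The threshold $\ep_k$ depends on $k$, and the theorem does not cover $C^\infty$ interfaces or continuous densities.
\end{rmk}

Here is the mechanism. Let $\ep$ be the size of the contrast. Near a hyperbolic point $u\approx aJz$, and we place the interface along the stable curve, with the patch below it. A bump on this curve, however small initially, is eventually drawn out into a vertical \emph{finger}. We call \emph{floor} the part of the interface that stays near the stable curve, and \emph{edges} the points where it meets the fingers.

To first order in $\ep$, a fully grown finger does not change the rate at which the floor is compressed. It does bend the floor and its own walls by $O(\ep)$, and so has an effect at second order. We compute this effect in Section \ref{s:edge}. Suppose that the edges $p_1\gg p_2\gg\cdots$ are widely separated and that each of them eats into the floor at relative speed $\ep^2/8$. Then their contraction rates $b_n=-\dot p_n/p_n$ obey
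\begin{equation}\label{gain}
b_{n+1}=\bigl(1+(c_*+o(1))\ep^2\bigr)b_n\quad\hbox{with}\quad c_*>0.
\end{equation}
This gain is permanent. We can therefore let a very long compression take place between the appearances of two consecutive fingers, which makes the initial bumps as flat as we wish. The rates still grow geometrically, so infinitely many fingers appear in finite time.

The stable curve depends on the future of the solution, so the initial patch has to be found as a fixed point. We prescribe a linear equation for the floor, solve it backward in time, and fit its coefficients to the true velocity within a convex set. A continuity argument then shows that the fit is exact. Regularity is needed only near the floor. For the fingers, information on the position of particles suffices.

\section{A priori estimates}

After a change of units, $\rho_2=\mu_2=1$. We set
$$\kappa:=\mu_1-1,\qquad\ep:=|\kappa|,\qquad L:=\log(1/\ep),\qquad\vt:=\ep^{0.99}.$$
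We choose, in this order, $k$, the number $\ep$, a background flow $\bar u$, a time $t_0$ with a cutoff $\chi$, and the size $\delta$ of the patch. The constants $C,c$ depend only on $k$, and $o(1)$ refers to $\ep\to0$. Constants denoted by $M$ may depend on all the parameters except the patch and its size.

\subsection{The background flow and an auxiliary system}

\begin{lem}\label{l:back}
For all $\alpha,K>0$ there is a smooth solution $\bar u$ of the homogeneous Navier--Stokes equations, invariant under the reflections in both axes, such that $\|\bar u\|_2\leq\alpha$ and
$$A(t):=\d_y\bar u_2(t,0)>0\ \hbox{ on }[0,1],\qquad\int_0^1A\,dt\geq K.$$
\end{lem}
\begin{proof}
Take $R$ large, $\alpha':=c\alpha(\log R)^{-1/2}$ and
$$\bar u(0):=\alpha'\!\!\sum_{n\in\N^2,\ 0<|n|\leq R}\frac{n_1n_2}{|n|^4}\bigl(-n_2\sin n_1x\cos n_2y,\ n_1\cos n_1x\sin n_2y\bigr).$$
Then $\|\bar u(0)\|_2\leq\alpha$. By the Hausdorff--Young inequality, $e^{t\Delta}\bar u(0)$ is $O(\alpha')$ in the norm $\sup_{t\leq1}\sum_{j\leq2}(t+R^{-2})^{1/4+j/2}\|\nabla^j\cdot\|_4$. The Duhamel bilinear form is bounded in this norm uniformly in $R$, so $\bar u-e^{t\Delta}\bar u(0)$ is $O(\alpha'^2)$ in it. By interpolation, the gradient of this difference is at most $C\alpha'^2/(t+R^{-2})$. The linear part contributes at least $c\alpha'/(t+R^{-2})$ to $A$. Hence $A>0$ and $\int_0^1A\geq c\alpha\sqrt{\log R}$.
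\end{proof}

To avoid an initial layer, we switch on the contrast gradually. Let $\chi(t)\in[0,1]$ be smooth, equal to $0$ near $t=0$ and to $1$ for $t\geq t_0$. With $m:=1_{\Omega_t}$ transported by $u$, consider
\begin{equation}\label{sw}
\begin{gathered}
\rho D_tu=\div(2\mu Du)-\nabla P,\qquad\div u=0,\qquad u(0)=\bar u(0),\\
\rho=1+\chi(\rho_1-1)m,\qquad\mu=1+\chi\kappa m,\qquad\textstyle\int P=0.
\end{gathered}
\end{equation}
For $t\geq t_0$ this is $(INS)$. The initial data in Theorem \ref{main} will be the state at time $t_0$. The next three statements are proved in the appendix.

\begin{prop}\label{p:local}
For every $C^{k,1/2}$ patch, \eqref{sw} has a unique maximal $k$-regular solution. If its lifespan $T$ is at most $1$, then $\int_0^T\|\nabla u\|_\infty dt=\infty$ and the interfaces are not uniformly $C^{1,\gamma}$ for any $\gamma>0$.

On compact subintervals of $[0,T)\cap[0,1]$, the Lagrangian velocity depends continuously, in the Lipschitz norm, on the initial curve in $C^2$. The Lagrangian parametrization of the interface and its time derivative are Lipschitz in time with values in $C^{k,1/2}$.
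\end{prop}

\begin{lem}\label{l:mat}
Let $q<\infty$. If $\ep$ is small in terms of $k$ and $q$, then for $t\leq1$, as long as the solution exists,
$$\sum_{j\leq k+1}\bigl(\|u^{(j)}\|_{W^1_q}+\|D_t^jP\|_q\bigr)\leq M.$$
Moreover, $u-\bar u$ tends uniformly to $0$ as $|\Omega_0|\to0$.
\end{lem}

\begin{lem}\label{l:schauder}
Let $B$ be a disc of radius $\lambda\leq1$. Assume that the interface misses $B$, or meets it in a graph through the center whose $C^{k,1/2}$ norm is at most $K$ after dilating $B$ to the unit disc. Let $G$ be a constant trace-free matrix. Then, in each phase of $\frac12B$ and in the dilated variable,
$$\|\nabla u-G\|_{C^{k-1,1/2}}\leq C_K\bigl(\lambda^{-1}\|\nabla u-G\|_{L_2(B)}+\ep|G|\bigr)+M_K\lambda.$$
\end{lem}

\subsection{The strain at a given scale}

From now on $\Omega_0$ is symmetric, $\Omega_0\subset B_{C\delta}$ and $0\in\d\Omega_0$. We measure positions and velocities relative to the particle issued from $0$, so that $u(t,0)=0$. Fix a smooth radial probability density $\psi$ supported in $B_1$ and define
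$$a(s)=a(t,s):=\int s^{-2}\psi(z/s)\,\d_yu_2\,dz.$$
By symmetry, the same average of $\nabla u$ equals $a(s)J$.

We use the following interior estimate. Let $\tilde u$ be symmetric and divergence free, let $\tilde a(s)$ be the corresponding average, and suppose $-\Delta\tilde u+\nabla\pi=\div S+F$ in $B_R$, where $R=2^Ns$ and $N\geq1$. Then, for $2\leq p<\infty$,
\begin{equation}\label{camp}
\|\nabla\tilde u-\tilde a(s)J\|_{p,s}\leq C_p\sum_{i=0}^N2^{-i/2}\|S\|_{p,2^is}+C_p\Bigl(\frac sR\Bigr)^{1/2}\bigl(\|\nabla\tilde u\|_{p,R}+R\|F\|_\infty\bigr).
\end{equation}
Indeed, the Calder\'on--Zygmund inequality handles the part of $S$ in $B_{2s}$. On the other dyadic annuli one uses that the gradient of the kernel is $O(|z|^{-3})$. What remains is $C^{1,1/2}$ in $B_{R/2}$.

\begin{lem}\label{l:strain}
There is $s_0>0$ such that, for all small $\delta$ and all $s\leq s_0$, one has $a(s)>0$ and
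\begin{equation}\label{strain}
\|\nabla u-a(s)J\|_{1000,s}+\sum_{j=1}^{k+2}|s^j\d_s^ja|\leq C\ep\,a(s),\qquad\frac12\leq\frac{a(t,\delta)}{A(t)}\leq2.
\end{equation}
\end{lem}
\begin{proof}
Let $e(s):=\|\nabla u-a(s)J\|_{1000,s}$ and $\varpi(s):=\min(1,\delta/s)^{1/500}$. Clearly $|s^j\d_s^ja|\leq Ce(s)$. Since $|\Omega_t|\leq C\delta^2$, the tensor $S=2\chi\kappa mDu$ satisfies $\|S\|_{1000,s}\leq C\ep(e+\varpi|a|)(s)$. Apply \eqref{camp} with $R\approx1$, use Lemma \ref{l:mat}, and iterate to remove $e$ from the right-hand side. This gives
$$e(s)\leq C\ep\sum_{2^is\leq1}2^{-i/3}(\varpi|a|)(2^is)+Ms^{1/3}.$$
Choose $s_0$ so that $Ms_0^{1/3}\leq\ep\min A$. By Lemma \ref{l:mat}, if $s_0$ and then $\delta$ are small, $a(s_0)=(1+O(\ep))A$ and the terms with $2^is>s_0$ contribute less than $Ms^{1/3}$. As long as $|s\d_sa|\leq a/20$ on $[s/2,s_0]$, we obtain
$$e(s)\leq C\ep\,a(s)\bigl(\varpi(s)+(s/s_0)^{1/4}\bigr).$$
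Only the values of $a$ on $[s,s_0]$ enter this deduction, so a continuity argument proves the bound for all $s\leq s_0$. Integrating $\d_s\log a$ from $\delta$ to $s_0$ gives the last claim.
\end{proof}

In particular $a(s)/a(s')\leq\max(s/s',s'/s)^{C\ep}$. We take $\delta$ so small that $Ms^{1/2}\leq\ep^{10}a(s)$ for $s\leq100\delta$. At these scales the terms involving $M$, which account for inertia, are then negligible, and we omit them. By Morrey's inequality, for $z,z'\in B_s$,
\begin{equation}\label{morrey}
\begin{aligned}
|u(z)-u(z')-a(s)J(z-z')|&\leq C\ep\,a(s)\,s^{1/500}|z-z'|^{1-1/500}\\
&\leq C\ep^{0.994}a(s)\bigl(|z-z'|+\ep^3s\bigr).
\end{aligned}
\end{equation}

\subsection{The flow induced by an edge}\label{s:edge}

Let $\Sigma:=(-1,1)\times(0,\infty)$. Near the outer edge and near the inner edge of a symmetric pair of wide fingers, the patch is modeled respectively by
$$m_-:=1_{\{y<0\}}+1_\Sigma\quad\hbox{and}\quad m_+:=1-1_\Sigma.$$
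Let $\mathsf E(z):=\frac1{4\pi}\bigl(-\log|z|\,{\rm Id}+z\otimes z/|z|^2\bigr)$ be the Stokeslet. The field
$$U^0(z):=4\int_{-1}^1\bigl(\mathsf E(z-s)-\mathsf E(s)\bigr)e_2\,ds$$
solves the Stokes system with right-hand side $\div(2\cdot1_\Sigma J)$. Note that $\div(1_{\{y<0\}}J)$ is a gradient. Put
$$Q(z):=\frac1\pi\log\frac{|z+1|}{|z-1|},\qquad\eta(x):=\frac{(1+x)\log|1+x|+(1-x)\log|1-x|}{2\pi}\cdot$$
Direct computation gives
\begin{equation}\label{U0}
U^0_1=yQ,\qquad U^0_2(x,0)=-2\eta(x),\qquad DU^0=y\begin{pmatrix}Q_x&Q_y\\Q_y&-Q_x\end{pmatrix}.
\end{equation}
Thus $DU^0$ is bounded and $\d_yU_2^0$ is odd in $y$. Apart from logarithmic singularities at $\pm1$, we have $|\nabla U^0|\leq C\min(|z|,|z|^{-1})$.

In a frame contracting with the edge, particles move with a velocity proportional to $(0,2y)-\sigma\kappa U^0$ for the model $m_\sigma$, $\sigma=\pm1$. We therefore expect the floor and the walls to be displaced by $-\sigma\kappa\Xi$, where
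$$\Xi(x,y):=\Bigl(\frac{\phi(x)}2\int_0^{\max(y,0)}Q(1,y')\,dy',\ \eta(x)\Bigr)$$
and $\phi$ is an odd cutoff supported near $\pm1$ with $\phi(1)=1$. After a modification of size $O(\ep^2L)$ near the singularities of $\nabla\Xi$, we may treat $\Xi$ as Lipschitz with constant $CL$.

Define $\cT:=\cT_1+\cT_2+\cT_3$, where, with $z=s+iy$,
$$\cT_1(x):=\frac1\pi\int_{-1}^1\frac{\eta(s)-\eta(x)}{s-x}\,ds,\qquad
\cT_2(x):=\frac1{2\pi}\sum_{s=\pm1}\int_0^\infty\frac{(s-x)y}{|z-x|^2}\,Q(1,y)\,dy,$$
$$\cT_3(x):=\frac2{\pi^2}\Re\int_\Sigma\frac{(s-x)y}{(z-x)^2(1-\bar z^2)}\,ds\,dy.$$
The function $\cT$ is odd, bounded and differentiable at $0$. For $x>0$ set
$$\Lambda_+(x):=\frac{\cT(x)}x,\qquad\Lambda_-(x):=\frac{\cT(x)-\frac12\min(x,1)}x\cdot$$

\begin{lem}\label{l:second}
Let $t\geq t_0$, $p>0$, $\sigma=\pm1$ and $0<x/2\leq x'\leq x\leq\ep^5\delta$. Put
$$m_*:=m_\sigma(\cdot/p),\quad U_*:=-\sigma pU^0(\cdot/p),\quad\Xi_*:=-\sigma p\,\Xi(\cdot/p),\quad\Psi:={\rm Id}+\kappa\Xi_*.$$
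Assume that:
\begin{enumerate}
\item[(i)] $\|\nabla u-a(x)(J+\kappa\nabla U_*)\|_{4,s}\leq\ep^{1.2}a(x)$ for $\ep^2x\leq s\leq\ep^{-2}x$;
\item[(ii)] $m(\Psi(z))=m_*(z)$ whenever $\ep^2x\leq|z|\leq\ep^{-2}x$ and $z$ is at distance at least $\ep^{1.15}|z|$ from the two axes and from the vertical lines through $\pm p$;
\item[(iii)] the points $Z,Z'$ have abscissas $x,x'$ and lie within $\ep^{1.15}x$ of $\Psi(x,0)$ and $\Psi(x',0)$, respectively.
\end{enumerate}
Then
\begin{equation}\label{second}
\frac{u_1(Z)}x-\frac{u_1(Z')}{x'}=\ep^2a(x)\Bigl(\Lambda_\sigma\Bigl(\frac xp\Bigr)-\Lambda_\sigma\Bigl(\frac{x'}p\Bigr)+O(\ep^{0.1})\Bigr).
\end{equation}
\end{lem}
\begin{proof}
Let $\check Z$ be the mirror image of $Z$, and set
$$W_Z(z):=\frac1{2x}\bigl(\mathsf E(z-Z)-\mathsf E(z-\check Z)\bigr)e_1,\qquad W:=W_Z-W_{Z'}.$$
The point forces generating $W$ have zero sum and zero first moments. Hence $|\nabla^jW|\leq Cx|z|^{-2-j}$ for $|z|\geq2x$. Test the momentum equation with $W$, cutting off its stream function at a distance of order one. Up to $O(Mx|\log x|)$, the left-hand side of \eqref{second} equals
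$$-2\kappa\int m\,Du:DW.$$
Rescale so that $x=1$ and $a(x)=1$. By \eqref{strain}, the complement of the annulus in (ii) contributes $O(\ep^{2.5})$. The same is true of the model integrals below.

In the annulus we insert (i), using that $\nabla W$ is locally in $L_{4/3}$. The integral of $|\nabla W|$ over the exceptional set of (ii) is $O(\ep^{1.15}L)$. Moving the poles vertically by $d$ changes $\nabla W$ by $O(d|\log d|)$ in $L_1$. Since $DU_*$ is bounded, we arrive at
\begin{equation}\label{two}
-4\kappa\int(m_*\circ\Psi^{-1})\,\d_yW_2-2\kappa^2\int m_*\,DU_*:DW+O(\ep^{2.1}).
\end{equation}
In the second integral the poles are now the points $z_0\in\{\pm x,\pm x'\}$ of the horizontal axis. In the first they are the points $\Psi(z_0)$.

Change variables by $\Psi$ in the first integral. With $H:=\d_y\mathsf E_{21}$,
$$H(\Psi(z)-\Psi(z_0))\det\nabla\Psi=H(z-z_0)+\kappa\div\bigl(H(z-z_0)(\Xi_*(z)-\Xi_*(z_0))\bigr)+O\Bigl(\frac{\ep^2L^2}{|z-z_0|}\Bigr).$$
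The cancellation of moments holds for all heights of the poles, so the combination of the four remainders is $O(\ep^2L^2|z|^{-3})$ at infinity. The term of order zero integrates to $0$, because $m_*$ is constant on vertical half-lines and $\mathsf E_{21}$ vanishes on the horizontal axis.

By symmetry and scaling, it remains to show that for $p=1$ and $W=\mathsf E(\cdot-x)e_1$,
\begin{equation}\label{form}
-4\int_{\d\{m_\sigma=1\}}\d_yW_2\,\bigl(\Xi_*-\Xi_*(x,0)\bigr)\cdot n-2\int m_\sigma DU_*:DW=x\Lambda_\sigma(x),
\end{equation}
with principal values at infinity. Here $W_2=(s-x)y/(4\pi|z-x|^2)$.

For either sign, the two walls give $\cT_2$, after an integration by parts in $y$. On the horizontal axis $4\d_yW_2=1/(\pi(s-x))$. So the horizontal part of the boundary gives $\cT_1$ if $\sigma=1$, and
$$\cT_1-\frac1\pi\int_\R\frac{\eta(s)-\eta(x)}{s-x}\,ds=\cT_1-\frac12\min(x,1)$$
if $\sigma=-1$. The last equality holds because $2\eta'$ is the Hilbert transform of $1_{(-1,1)}$, and the square of that transform is $-{\rm Id}$.

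Finally, $DU^0:DW$ has integral zero over each half-plane $\pm y>0$. Indeed, $U^0$ solves the homogeneous Stokes system there, and both $(DU^0)_{12}$ and $W_2$ vanish on the axis. The last term of \eqref{form} is thus $-2\int_\Sigma DU^0:DW$. It equals $\cT_3$, by \eqref{U0} and
$$DW=\frac{s-x}{4\pi|z-x|^2}\Bigl({\rm Id}-2\,\frac{(z-x)\otimes(z-x)}{|z-x|^2}\Bigr),\qquad Q_x+iQ_y=\frac2{\pi(1-\bar z^2)}\cdot\qedhere$$
\end{proof}

The construction depends on the following sign.

\begin{lem}\label{l:sign}
One has $c_*:=\frac14-\cT'(0)>0$.
\end{lem}
\begin{proof}
Since $\pi\eta(s)=\sum_{n\geq0}s^{2n+2}/((2n+1)(2n+2))$ on $[-1,1]$,
$$\cT_1'(0)=\frac1\pi\int_{-1}^1\frac{\eta(s)}{s^2}\,ds=\frac2{\pi^2}\sum_{n\geq0}\frac1{(2n+1)^2(2n+2)}=\frac14-\frac{2\log2}{\pi^2}\cdot$$
Next, with $s=y^2$,
$$\cT_2'(0)=\frac1{4\pi^2}\int_0^\infty\frac{1-s}{(1+s)^2}\log\Bigl(1+\frac4s\Bigr)ds\leq\frac1{4\pi^2}\int_0^1(1-s)\log\frac5s\,ds<\frac{0.39}{\pi^2}\cdot$$
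For the third term we integrate first in the radial variable:
$$\cT_3'(0)=\frac2{\pi^2}\Re\int_\Sigma\frac{y\bar z}{z^3(1-\bar z^2)}=\frac4{\pi^2}\Re\int_0^{\pi/2}e^{-3i\theta}\sin\theta\ {\rm artanh}(1-i\tan\theta)\,d\theta.$$
With $s=\tan\theta$, a primitive of $e^{-3i\theta}\sin\theta$ is $s^2/(2(1+is)^2)$. Integration by parts gives
$$\cT_3'(0)=\frac2{\pi^2}\Re\int_0^\infty\frac{s\,ds}{(1+is)^2(2-is)}=\frac2{\pi^2}\Bigl(\frac13-\frac29\log2\Bigr)<\frac{0.36}{\pi^2}\cdot$$
Hence $\pi^2c_*>2\log2-0.75>0$.
\end{proof}

\section{The proof of Theorem \ref{main}}

\subsection{A compact family of patches}

For a function $F$ on $I:=[-3\delta,3\delta]$, let $|F|_{x,\lambda}$ be the largest of the numbers
$$\lambda^j|F^{(j)}(x)|\ \ (0\leq j<k),\qquad\lambda^{k-1/2}\sup_{0<|x'-x|\leq\lambda}\frac{|F^{(k-1)}(x')-F^{(k-1)}(x)|}{|x'-x|^{1/2}}\cdot$$
Put $r_0:=\delta\exp(-\ep^{-1.1})$. Let $\cF$ be the set of even functions $f$ on $I$ with $f(0)=0$ and
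$$|f'|_{x,\,\ep^3\sqrt{x^2+r_0^2}}\leq1\quad\hbox{for all }x\in I.$$
It is convex, and compact in $C^2$. Fix a smooth bounded symmetric convex domain $\Omega\supset(-3,3)\times(-9,0)$ whose boundary contains $[-3,3]\times\{0\}$. Fix also an even cutoff $\phi_0$ supported in $(-3,3)$ and equal to $1$ on $[-2,2]$. To $f\in\cF$ we associate the image $\Omega_0$ of $\delta\Omega$ under $(x,y)\mapsto(x,y+\phi_0(x/\delta)f(x))$, and the corresponding solution of \eqref{sw}.

After dilation by $1/\delta$, these patches form a family which is independent of $\delta$ and bounded in $C^{k,1/2}$. As long as the dilated Lagrangian parametrization stays close to its initial value in that space, Lemmas \ref{l:schauder} and \ref{l:strain} bound its time derivative by $C(\ep)A(t)$. We can therefore fix $t_0\in(0,1)$, depending only on $k,\ep,\bar u$, so that all these solutions exist beyond $t_0$ when $\delta$ is small. At time $t_0$ the patch has diameter $O(\delta)$, and the energy is small by Lemmas \ref{l:back} and \ref{l:mat}.

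By Proposition \ref{p:local}, it suffices to show that some lifespan is at most $1$ when the number $K$ of Lemma \ref{l:back} is large in terms of $k$ and $\ep$. \emph{We assume from now on that all these solutions exist on $[0,1]$.} By compactness, their velocity gradients are then uniformly bounded.

\subsection{A model for the floor}

Given $f$ and its solution, define
$$\dot r=-(1+1/L)\,a(r)\,r,\quad r(0)=r_0,\qquad\tau(t):=\int_0^ta(r)\,dt',$$
$$\bx:=\sqrt{x^2+r(t)^2},\qquad\ha(t,x):=a(t,\bx),\qquad|F|_x:=|F|_{x,\,\ep^3\bx}.$$
We may assume that $t_0$ was chosen so small that $\tau(t_0)<1$. The \emph{clock} along a curve $x(t)$ is $\theta:=\int\ha(t,x(t))\,dt$.

Let $\cK$ be the set of measurable $v=(v_1,v_2)$ on $[0,1]\times I$ such that $v_1$ is odd and $v_2$ is even in $x$, $v$ vanishes for $x=0$ and for $|x|\geq2\delta$, and $\|v(t)\|_{C^{k,1/2}}\leq R_0$. It is convex and weakly compact in $L_2$. We take $R_0$ so large that the last bound follows from \eqref{C1} below, for every $f\in\cF$.

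Given $(f,v)\in\cF\times\cK$, let $X(t,\xi)$ be the flow of
$$V:=-\ha x+v_1.$$
The \emph{edges} $p_n(t)$ solve
\begin{equation}\label{edges}
\dot p_n=V(p_n)-\sigma_nh_n\,\ha(p_n)\,p_n,\qquad\sigma_n:=(-1)^n.
\end{equation}
We take $p_0(0)=\delta$ and $h_0:=\ep L$. For each $i\geq1$, two edges are born when $\tau=iL^4$, at $p_{2i-1}=(1+\ep)r$ and $p_{2i}=r$. For $n\geq1$,
$$h_n:=\ep^2/8+\ep\exp(-\ep\theta_n/L^2),$$
where $\theta_n$ is the clock along $p_n$, counted from birth. Let $N=N(t)$ be the index of the last edge born. It is finite on $[0,1]$. The \emph{fingers} are the sets $p_{2i}\leq|x|\leq p_{2i-1}$, and the \emph{floor} $F_t$ is their complement in $(-p_0,p_0)$. By \eqref{edges}, trajectories of $V$ can leave the floor but cannot enter it.

The \emph{depth} beyond the edge $p_n$ is $\nu_n:=\sigma_n(|x|-p_n)/(h_np_n)$. Fix a smooth function $\varphi$, positive on $(0,3/4)$ and zero elsewhere, with $\|\varphi\|_{C^{k+1}}$ small in terms of $k$. Let $\tilde\eta$ be $\eta$ smoothed at scale $\ep^2$ near $\pm1$. Set
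$$\beta:=\ha\sum_{n=1}^N\omega_nh_np_n\,\varphi(\nu_n),\qquad w:=2\kappa\,\ha\sum_{n=1}^N\omega_n\sigma_np_n\,\tilde\eta(x/p_n).$$
Here $\omega_1=\omega_2=1$. For $i\geq2$, $\omega_{2i-1}=\omega_{2i}$ is a fixed continuous function of $\min_{1\leq j\leq2i-2}\log(p_j/p_{2i-1})$, with values in $[0,1]$, equal to $0$ below $1$ and to $1$ above $2$. These weights keep the sums locally bounded whatever the positions of the fingers. They will turn out to equal $1$.

The model floor is the graph of the solution $g$ of the backward problem
\begin{equation}\label{g}
g_t+Vg_x=\ha g+w+v_2-\beta,\qquad g(1,\cdot)=0.
\end{equation}
The term $w$ is the vertical velocity induced by the fingers to first order. The artificial term $-\beta$ acts inside the fingers and holds the graph down. The fluid does not feel it, so particles that cross an edge will rise.

\subsection{The fixed point}

Let $\cC(f,v)$ be the set of $\tilde v\in\cK$ such that, for almost all $t$ and all $x$,
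\begin{align}
|\d_x\tilde v|_x&\leq\vt\,\ha,\label{C1}\\
|\tilde v_2|&\leq\ha\,\bx\bigl(\ep^{1.2}+\vt(\bx/p_0)^{1/4}\bigr).\label{C2}
\end{align}
Let $Z(t,\xi)$ be the fluid particle issued from $(\xi,f(\xi))$, $|\xi|\leq\delta$. Define $v^\sharp$ on $F_t$ by
\begin{equation}\label{vsharp}
\d_tZ=\bigl(-\ha(X)X,\ \ha(X)Z_2+w(X)\bigr)+v^\sharp(X),\qquad X=X(t,\xi),
\end{equation}
and set
$$\mathcal E(\tilde v):=\int_0^1\!\!\int_{\{X\in F_t\}}{\rm dist}(X,I\setminus F_t)\,|\tilde v-v^\sharp|(t,X)\,d\xi\,dt.$$
Let $\Pi$ be the $L_2$ projection onto $\cF$. Consider the set-valued map
$$(f,v)\longmapsto\{\Pi g(0,\cdot)\}\times\{\hbox{minimizers of }\mathcal E\hbox{ on }\cC(f,v)\}.$$
Its values are nonempty, convex and compact. Its graph is closed, for the following reasons. If $f^j\to f$ and $v^j\rightharpoonup v$, then the birth times, edges and flows converge, and so does $g$. The functionals $\mathcal E$ converge uniformly on $\cK$, and they are convex and weakly lower semicontinuous. The weights in \eqref{C1}--\eqref{C2} converge uniformly, so each of the sets $\cC(f^j,v^j)$ and $\cC(f,v)$ contains the other multiplied by a factor tending to $1$.

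The Kakutani--Fan--Glicksberg theorem \cite{Gl} states that such a map on a compact convex subset of a locally convex space has a fixed point. We fix one, $(f,v)$.

By \eqref{C1}, the edges and the trajectories of $V$ have logarithmic derivative $-\ha(1+O(\vt))$. This has three consequences. First, $p_n\geq r$. Second, two such curves at logarithmic distance at most $L^6$ change this distance by $O(\vt)$ per unit of clock. Third, a finger with edge $p_n$ always has width at least $0.9h_np_n$, since its relative width increases whenever it is below $2h_n$. In particular $\beta=0$ on $F_t$.

\begin{lem}\label{l:g}
One has $|g|\leq C\vt\bx$ and $|g_x|_x\leq1$ on $[0,1]\times I$. Hence $f=g(0,\cdot)$.
\end{lem}
\begin{proof}
Let $Y(t')$ be the trajectory of $V$ starting from $x$ at time $t$, and $\theta$ its clock. Then
\begin{equation}\label{duh}
g(t,x)=\int_t^1e^{-\theta}(\beta-w-v_2)(t',Y(t'))\,dt'.
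\end{equation}
The source is $O(\vt\ha\bx)$, and the norm $|\cdot|_x$ of its derivative is at most $C(\|\varphi\|_{C^{k+1}}+\vt)\ha$. By \eqref{strain} and \eqref{C1} we have $|V_x+\ha|_x\leq C\vt\ha$, so
$$\d_xY=e^{-\theta(1+O(\vt))},\qquad\langle Y\rangle=\bx\,e^{-\theta(1+O(1/L))}.$$
The bound on $g$ follows.

Now measure $x$ and $Y$ in the units $\ep^3\bx$ and $\ep^3\langle Y\rangle$. Differentiating the flow equation and using Gronwall's lemma, we see that the derivatives of $x\mapsto Y$ and $x\mapsto\theta$ up to order $k$, and their H\"older quotients, are at most $Ce^{C\theta/L}$. The $x$-derivative of the integrand in \eqref{duh} carries the factor $e^{-\theta}\langle Y\rangle/\bx$. Its norm is therefore at most
$$C(\|\varphi\|_{C^{k+1}}+\vt)\,e^{-2\theta+C\theta/L}\,\dot\theta.$$
If two trajectories separate by more than one unit, we estimate their remaining contributions to the H\"older quotient separately. This is harmless, because the separation grows like $e^{C\theta/L}$ while the tails decay like $e^{-\theta}$. Integrating, and using the smallness of $\varphi$, we get $|g_x|_x\leq1$. Since $g$ is even and $g(t,0)=0$, it follows that $g(0,\cdot)\in\cF$.
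\end{proof}

\subsection{The geometry of the interface}

Set $\ell_n:=\log(p_n/p_{n+1})$ and $b_n:=-\dot p_n/p_n$. Before the first birth, $p_1$ is read as $r$ in these definitions. Let $t_1$ be the supremum of the times $t\leq1$ such that the following hold on $[0,t]$:
\begin{enumerate}
\item[(B1)] $v=v^\sharp$ on the floor, for almost every time;
\item[(B2)] $\frac12\ep^{-1.1}\leq\ell_0\leq2\ep^{-1.1}$;
\item[(B3)] for $1\leq n<N$ one has $\ell_n\leq L^5$, and also $\ell_n\geq L^2$ if $n$ is even or $n\leq N-1/\ep$.
\end{enumerate}
We shall prove that $t_1<1$ and that these properties extend beyond $t_1$, which is the desired contradiction. Until the last step, $t\leq t_1$. By (B3), each $\omega_n$ equals $1$, and remains so for the next $L^2$ units of its clock, even past $t_1$.

By (B1), \eqref{g} and \eqref{vsharp},
\begin{equation}\label{floor}
Z(t,\xi)=\bigl(X,g(t,X)\bigr)\quad\hbox{as long as }X=X(t,\xi)\in\overline{F_t}.
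\end{equation}
So the graph of $g$ over the floor is part of the interface. We now locate the rest.

On the boundary of the square $\mathcal S_t:=(-p_0,p_0)^2$ we have $u=\ha(p_0)(Jz+O(\ep p_0))$ by \eqref{morrey}. Since $h_0=\ep L$, no particle enters $\mathcal S_t$. Every other interface particle in $\mathcal S_t$ has therefore \emph{escaped} from the floor, either by crossing an edge $\pm p_n$ with $n\geq1$, or by lying in a finger at its birth. By symmetry we consider only $x>0$.

Along a trajectory of $V$ with $|\nu_n|\leq L$ we have $d\nu_n/d\theta=1+o(1)$. Let
$$\Phi(\nu):=\int_0^\infty e^{-2\theta}\varphi(\nu+\theta)\,d\theta,\qquad\hbox{so that }\Phi'(0)=2\Phi(0)>0.$$
To use \eqref{duh} we need enough clock to remain before time $1$. We ensure this by a convention. In the definition of the model, extend time to $[1,2]$ by setting $v=0$ and $a\equiv L^3$ there, with no further births. Impose the final condition of \eqref{g} at $t=2$ instead of $t=1$, and extend the integral \eqref{duh} accordingly. The fixed point argument and Lemma \ref{l:g} are unaffected.

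Differentiating \eqref{duh} now shows that, for $0\leq\nu_n\leq1$ inside a finger with edges $p_n$ and $p_{n'}$,
\begin{equation}\label{slope}
\sigma_ng_x=\Phi'(\nu_n)-\Phi'(\nu_{n'})+o(1).
\end{equation}
In particular $\sigma_ng_x(p_n)=2\Phi(0)+o(1)$.

Let $Z$ be a particle that escaped at $p_n$. Let $E_n:=(p_n,g(p_n))$ and
$$\zeta:=(Z-E_n)/p_n+(0,\Phi(0)h_n).$$
At the time of escape, $|\zeta|\leq Ch_n$ and $\zeta_2\geq ch_n$. This is clear for a particle crossing the edge. For a particle caught at birth, \eqref{slope} gives $\zeta_2/h_n=\Phi(\nu_n)+\Phi(1-\nu_n)+o(1)$.

By \eqref{edges} and \eqref{floor}, $\dot E_n=u(E_n)-\sigma_nh_n\ha p_n(1,g_x(p_n))$. Hence \eqref{morrey} gives, as long as $|\zeta|\leq2\ep^{-2}$,
\begin{equation}\label{zeta}
\frac{d\zeta}{d\theta_n}=(\sigma_nh_n,\ 2\zeta_2)+o(h_n)+O(\vt|\zeta|).
\end{equation}
So, at $\theta$ units of clock after the escape,
\begin{equation}\label{rise}
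\frac{d\zeta_2}{d\theta}=(2+o(1))\zeta_2,\qquad|\zeta_1|\leq C(1+\theta)h_n+C\vt\zeta_2.
\end{equation}
The height $\zeta_2=\ep^{-2}$ is reached within $CL$ units. The particle is then in the cone $|x|\leq C\vt y$. By \eqref{morrey} it rises in this cone until it leaves $\mathcal S_t$.

We conclude that the escaped particles in $\mathcal S_t$ lie within $C\vt|z|$ of the half-lines $\{|x|=p_n,\,y\geq0\}$ or $\{x=0,\,y\geq0\}$. The lower part of the square belongs to the patch. A vertical segment that avoids the neighborhoods of these half-lines crosses the interface only on the floor. Therefore, with $m_0:=1_{\{y<0\}}-\sum_{n=1}^N\sigma_n1_{p_n\Sigma}$,
\begin{equation}\label{crude}
|\{m\neq m_0\}\cap B_s|\leq C\vt s^2\quad\hbox{for }r\leq s\leq p_0.
\end{equation}

\begin{lem}\label{l:reg}
On $\overline{F_t}$ one has $|\d_xv^\sharp|_x\leq C\ep^{0.994}\,\ha$.
\end{lem}
\begin{proof}
To apply Lemma \ref{l:schauder} up to the edges, we need regularity slightly beyond them. Enlarge the floor by the intervals $0\leq\nu_n<1/10$, $n\geq0$. Put $d:=1-10\nu_n$ on these intervals, $d:=1$ on the floor, and $\lambda(x):=\ep^3\bx d(x)$.

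By \eqref{morrey}, every fluid particle within $O(h_np_n)$ of $E_n$ satisfies $d\nu_n/d\theta=1+o(1)$. For $n=0$ this holds along the whole side of $\mathcal S_t$. By \eqref{rise} and $|g_x|\leq1$, an escaped particle is within $O(h_np_n)$ of the graph of $g$ only during a bounded clock interval after its escape. Hence the interface particles near $E_n$ with $0\leq\nu_n<1/10$ are exactly those which were on the graph of $g$ less than one unit earlier and have not yet reached depth $1/10$.

We claim that over the enlarged floor these particles, together with those of \eqref{floor}, form the graph of a function $\tilde g$ with $|\tilde g_x|_{x,\lambda(x)}\leq C_1$, where $C_1$ depends only on $k$. The claim holds at $t=0$. Suppose that it holds up to some time with $2C_1$ in place of $C_1$. The disc of radius $\lambda(x)$ about $(x,\tilde g(x))$ then meets no other part of the interface. By Lemma \ref{l:schauder} and \eqref{strain}, the rescaled $C^{k-1,1/2}$ norm of $\nabla u-\ha(x)J$ in each phase of the half-size disc is at most
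\begin{equation}\label{whit}
C(C_1)\,\ep\,(\ep^3d)^{-1/500}\,\ha.
\end{equation}
Take a material arc of length $c\lambda(x)$ over a point $x$ of an added interval, and follow it backward until it lies on the graph of $g$. This takes less than one unit of clock. Meanwhile $d$ increases at rate at least $9$ until it equals $1$, so the time integral of \eqref{whit} is $o(1)$. By Gronwall's lemma, the arc is the image of an arc of the graph of $g$ under $e^{\theta J}$ with $\theta\leq1$, up to a translation and an error $o(1)$ in the rescaled $C^{k,1/2}$ norm. By Lemma \ref{l:g} we recover the constant $C_1$, and the claim follows by continuity.

On the floor, \eqref{whit} holds with $d=1$, and $v^\sharp=u(x,g)-(-\ha x,\ha g+w)$. Since $|w_x|_x\leq C\ep L\ha$, the lemma follows from \eqref{strain} and Lemma \ref{l:g}.
\end{proof}

\subsection{The growth of the strain}

Let $U:=-\sum_{n=1}^N\sigma_np_nU^0(\cdot/p_n)$. This field solves the Stokes system with right-hand side $\div(2m_0J)$, and it vanishes for $t\leq t_0$.

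\begin{lem}\label{l:first}
Let $e_1(s):=\ep^{1.24}+\ep L(s/p_0)^{1/2}$. For $r\leq s\leq10p_0$ and $|x|\leq p_0$,
\begin{gather}
\|\nabla u-a(s)(J+\kappa\nabla U)\|_{4,s}+|s\d_sa|\leq Ce_1(s)\,a(s),\label{first}\\
|u(x,g)-(-\ha x,\ \ha g+w)|\leq Ce_1(\bx)\,\ha\bx.\label{first2}
\end{gather}
\end{lem}
\begin{proof}
For $s\geq p_0/4$, \eqref{first} follows from \eqref{strain}. Otherwise, apply \eqref{camp} with $p=4$ and $R\approx\min(p_0,s/\ep)$ to $\tilde u:=u-a(s)(Jz+\kappa U)$. The source is
$$S=2\chi\kappa\bigl((m-m_0)a(s)J+m(Du-a(s)J)\bigr).$$
By \eqref{crude} and \eqref{strain}, its averages are $O(\ep\vt^{1/4}a(s))$, and $\|\nabla\tilde u\|_{4,R}\leq C\ep La(s)$. Since $\d_yU_2$ is odd in $y$, it has zero mean against radial weights. This proves \eqref{first}. Then \eqref{first2} follows from Morrey's inequality, \eqref{U0}, the bound $|g|\leq C\vt\bx$ and the log-Lipschitz continuity of $U$.
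\end{proof}

\subsubsection*{Young edges}
Call $p_n$ \emph{young} if $n\geq\max(1,N-2/\ep)$. By \eqref{first2} and (B2),
$$b_n=\ha(p_n)\bigl(1+\sigma_nh_n+O(\ep^{1.24})\bigr)\quad\hbox{for }n\geq1.$$
Together with \eqref{first}, this shows that $\log(p_N/r)$ grows from $0$ to $L^3+o(1)$ between two births. By \eqref{first} and (B3), all young edges satisfy
\begin{equation}\label{young}
b_n=(1+o(1))\dot\tau,\qquad\dot\theta_n=(1+o(1))\dot\tau,
\end{equation}
$$\dot\ell_n=b_{n+1}-b_n=-\sigma_n\bigl(h_n\dot\theta_n+h_{n+1}\dot\theta_{n+1}\bigr)+O(\ep^{1.2}\dot\tau).$$
An edge stays young during $O(L^4/\ep)$ units of $\tau$, so the error integrates to $o(1)$. Over this period $\int h_n\,d\theta_n\leq L^2+o(1)$. As soon as $n\leq N-1/\ep$ we have $\theta_n,\theta_{n+1}\geq L^4/(3\ep)$. Both integrals are then $L^2+o(1)$, and $h_n=\ep^2/8+O(\ep^3)$. Hence, while $p_n$ is young,
\begin{equation}\label{young2}
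\begin{aligned}
&\ell_n=L^3+O(L^2)&&\hbox{for even }n,\\
&\ell_n\leq2L^2+o(1)&&\hbox{for odd }n,\hbox{ with equality once }n\leq N-1/\ep.
\end{aligned}
\end{equation}

\subsubsection*{Old edges}
Call $p_n$ \emph{old} if $1\leq n<N-2/\ep$.

\begin{lem}\label{l:old}
If $p_n$ is old, then \eqref{gain} holds and $|b_0-b_1|\leq C\vt b_1$.
\end{lem}
\begin{proof}
Let $p_{n+1}\leq x\leq p_0e^{-L^2}$, and let $p_j$ be the one among $p_1,\dots,p_{n+1}$ which is closest to $x$ on the logarithmic scale. All other edges, and $r$, are at logarithmic distance at least $L^2/2$ from $x$. We check the hypotheses of Lemma \ref{l:second} with $p=p_j$, $\sigma=\sigma_j$, and $Z,Z'$ on the graph of $g$. At scales between $\ep^4x$ and $\ep^{-4}x$, the contributions of the other edges to $U$ and $w$ are smaller than any power of $\ep$. So (i) follows from \eqref{first}.

Next we use \eqref{duh} at a point $\bar x$ in this range of scales. The part $\theta\geq L^2$ of the integral is negligible. For $\theta\leq L^2$, the trajectory is multiplied by $e^{-\theta}(1+O(\vt L^2))$, and so is every edge within logarithmic distance $L^2$ of it. Moreover $\beta=O(\ep^2\ha Y)$, and $v_2=O(\ep^{1.2}\ha Y)$ by \eqref{C2}. These facts use only \eqref{C1}--\eqref{C2}, so they hold past $t_1$ as well. Therefore
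\begin{equation}\label{refg}
g(\bar x)=-2\sigma\kappa p\,\eta(\bar x/p)\int_0^\infty e^{-2\theta}d\theta+O(\ep^{1.2}\bar x)=-\sigma\kappa p\,\eta(\bar x/p)+O(\ep^{1.2}\bar x).
\end{equation}
This gives (iii).

Consider now a particle that escaped at $p_j$ and has $\zeta_2\leq\ep^{-2}$. It escaped at most $CL$ units ago, and $h_j=O(\ep^2)$ since then. By \eqref{first}, \eqref{U0} and \eqref{rise},
$$\frac{d\zeta_1}{d\theta}=-\sigma\kappa\,\zeta_2\,Q(1,\zeta_2)+O\bigl(\ep^{1.2}(1+\zeta_2)\bigr).$$
By \eqref{zeta},
$$\frac d{d\theta}\,\Xi_1(1,\zeta_2)=\zeta_2\,Q(1,\zeta_2)+O\bigl(\vt L(1+\zeta_2)\bigr).$$
Integrating and using \eqref{refg} at the edge, we find $|Z-\Psi(p,p\zeta_2)|\leq C\ep^{1.2}L|Z|$.

Any other escaped particle at the scales under consideration has passed the height $\zeta_2=\ep^{-2}$ relative to its own edge. In the cone $y\geq|x|$ we have $|U_1|\leq C|x|$. So from the height $\zeta_2=2$ on, \eqref{first} gives
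$$\frac d{dt}\frac{Z_1}{Z_2}=a(|Z|)\Bigl(-(2+o(1))\frac{Z_1}{Z_2}+O(\ep^{1.24})\Bigr).$$
Here we used that $|Z|/p_0$ increases. With \eqref{rise}, this yields $|Z_1|\leq C\ep^{1.24}Z_2$.

At these scales the interface thus lies within $C\ep^{1.2}L|z|$ of $\Psi(\d\{m_*=1\})$ or of the vertical axis. Counting crossings along the images of vertical segments under $\Psi$, as for \eqref{crude}, we obtain (ii).

We now add up \eqref{second} along a dyadic chain from $p_n$ to $p_{n+1}$. The chain has $O(L^5)$ steps, and $a$ varies along it by a factor $1+O(\ep L^5)$. On its upper half $j=n$, and on its lower half $j=n+1$. Since $\Lambda_\pm$ has a limit at $0$ and tends to $0$ at infinity,
$$\frac{V(p_n)}{p_n}-\frac{V(p_{n+1})}{p_{n+1}}=\ep^2b_n\bigl(\Lambda_{\sigma_n}(1)-\Lambda_{\sigma_n}(0)-\Lambda_{-\sigma_n}(1)+o(1)\bigr).$$
The main term in the bracket is $-\cT'(0)$ for odd $n$ and $\frac12-\cT'(0)$ for even $n$. By \eqref{edges}, we obtain $b_{n+1}-b_n$ by adding $\frac14$ to the bracket in the first case and $-\frac14$ in the second. Both cases give $c_*$, which proves \eqref{gain}.

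Finally, the chain from $p_1$ to $p_0e^{-L^2}$ has $O(\ep^{-1.1})$ steps. Along it $u_1(x,g)/x$ changes by $O(\ep b_1)$. From $p_0e^{-L^2}$ to $p_0$, it changes by $O(\ep L^2b_1)$, by \eqref{strain} and \eqref{morrey}. This proves the second assertion.
\end{proof}

\subsection{Conclusion}

By \eqref{gain}, \eqref{young} and Lemma \ref{l:sign},
$$b_n\leq C\exp\bigl(-c\ep^2(N-n)\bigr)\dot\tau\quad\hbox{for }1\leq n\leq N.$$
Since $N$ increases by $2$ each time $\tau$ increases by $L^4$, the integral over the whole life of $p_n$ up to $t_1$ satisfies
\begin{equation}\label{life}
\int^{t_1}b_n\,dt\leq CL^4\ep^{-2}.
\end{equation}
For $n=1$ this includes the period before the first birth, and it gives $p_1\geq c(\ep)\delta$. Hence $b_1\geq c(\ep)A(t)$ by Lemma \ref{l:strain}, and
$$c(\ep)\int_0^{t_1}A\,dt\leq CL^4\ep^{-2}.$$
These constants do not depend on $\bar u$. If $K$ is large enough in Lemma \ref{l:back}, then $t_1<1$.

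It remains to extend (B1)--(B3) beyond $t_1$. Once $p_n$ is old, $\ell_n$ increases, and by \eqref{gain} and \eqref{life} its total increase is at most $CL^4$. With \eqref{young2}, this shows that (B3) holds strictly, also at birth times.

While $p_1$ is not old, \eqref{first} shows that $a$ varies by a factor $1+O(\ep^{0.14})$ between $p_1$ and $p_0$. So $\ell_0$ changes by $O(\ep^{-0.86}L^4)$ during this period. Afterwards, by Lemma \ref{l:old} and \eqref{life}, it changes by $O(\vt L^4\ep^{-2})=O(\ep^{-1.01}L^4)$. Thus (B2) also holds strictly.

We turn to (B1). At time $t_1$, Lemma \ref{l:reg} and \eqref{first2} show that $v^\sharp$ satisfies \eqref{C1}--\eqref{C2} on the floor with right-hand sides multiplied by $o(1)$. By \eqref{morrey} and \eqref{strain}, its difference quotient between the two edges of any finger is $o(\vt)\ha$. The maps $X$, $Z$ and $\d_tZ$ are Lipschitz in time with values in $C^{k,1/2}$, the set of labels on the floor decreases, and no birth occurs just after $t_1$. By \eqref{vsharp}, these bounds therefore persist up to a fixed factor on some interval $[t_1,t_2]$ with $t_2>t_1$.

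On this interval, extend $v^\sharp$ by linear interpolation across the fingers, and to zero on $p_0\leq|x|\leq2p_0$. Smooth the corners outside the floor at scale $\ep^3\bx$. This costs a constant factor, so the extension satisfies \eqref{C1}--\eqref{C2}. Replacing $v$ by it on $[t_1,t_2]$ gives an element of $\cC(f,v)$ for which the integrand of $\mathcal E$ vanishes on that interval. Since $v$ is a minimizer, $v=v^\sharp$ on the floor for almost every $t\in[t_1,t_2]$.

This contradicts the definition of $t_1$, and proves Theorem \ref{main}.\qed

\section{Appendix}

We first prove Lemmas \ref{l:mat} and \ref{l:schauder} for smooth interfaces. The general case follows from the approximation in the proof of Proposition \ref{p:local}.

\begin{proof}[Proof of Lemma \ref{l:mat}]
Write $P^{(j)}:=D_t^jP$. The identity $D_t\div S=\div(D_tS-S\,{}^T\nabla u)$ gives
\begin{equation}\label{hier}
\rho u^{(j+1)}+f_j=\div(2\mu Du^{(j)}+R_j)-\nabla P^{(j)},\qquad\div u^{(j)}=d_j.
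\end{equation}
Here $f_j$ is linear in $u^{(1)},\dots,u^{(j)}$. If $\nabla u^{(i)}$ and $P^{(i)}$ are given the weight $i+1$, then $R_j$ and $d_j$ are polynomials of weight at most $j+1$ in these quantities with $i<j$. The pressure does not occur in $d_j$. All coefficients are bounded, and constant in space in each phase.

Treating $\mu-1$ as a perturbation in the Stokes estimate, we have, for $2\leq p\leq p_*$ and $\ep$ small in terms of $p_*$,
\begin{equation}\label{ell}
\|(\nabla u^{(j)},P^{(j)})\|_p\leq M\bigl(\|(u^{(j+1)},f_j)\|_2+\|(R_j,d_j)\|_p\bigr).
\end{equation}
Each of the finitely many steps below divides the available exponent by a constant, so we take $p_*$ large in terms of $k$ and $q$.

The energy estimate bounds $u$ in $L_\infty(L_2)\cap L_2(H^1)$. The Leray projection of $\rho u^{(1)}$ is $O(\|\nabla u\|_2)$ in $H^{-1}$. As in \cite{Des}, Ladyzhenskaya's inequality then gives $\|\nabla u\|_4^2\leq M\|\nabla u\|_2\|u^{(1)}\|_2$. The pressure is the sum of a term that is $O(\|\nabla u\|_2)$ in $L_2$ and a term that is $O(\|u^{(1)}\|_2)$ in $H^1\subset BMO$. Also $d_1=-2\det\nabla u$ is $O(\|\nabla u\|_2^2)$ in the Hardy space \cite{CLMS}. Hence $|\int Pd_1|\leq M\|\nabla u\|_2^2\|u^{(1)}\|_2$. Testing \eqref{sw} with $u^{(1)}$ yields
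$$\frac d{dt}\int\mu|Du|^2+\int\rho|u^{(1)}|^2\leq M\|\nabla u\|_2^2\bigl(1+\|u^{(1)}\|_2\bigr).$$
This bounds $u$ in $L_\infty(H^1)$ and $u^{(1)}$ in $L_2(L_2)$.

We now bound $u^{(j)}$ in $L_\infty(L_2)\cap L_2(H^1)$ by induction on $j\geq1$. Let $Y:=1+\|u^{(j)}\|_2$. Testing \eqref{hier} with $u^{(j)}$ gives
\begin{multline*}
\frac d{dt}\Bigl(\frac12\int\rho|u^{(j)}|^2-\int P^{(j-1)}d_j\Bigr)+2\int\mu|Du^{(j)}|^2\\
\leq-\int P^{(j-1)}D_td_j-\int R_j:\nabla u^{(j)}+MY^2.
\end{multline*}
By \eqref{ell}, the quantities of weight $j$ are $O(Y)$ in $L_p$, and those of lower weight are bounded. Counting weights, the right-hand side is at most $\frac14\|\nabla u^{(j)}\|_2^2+h(t)Y^2$. Here $h=MY^2$ if $j=1$ and $h=M(1+\|\nabla u^{(1)}\|_2)$ if $j\geq2$, so $h$ is bounded in $L_1$.

The correction $\int P^{(j-1)}d_j$ is $O(Y)$ if $j=1$. If $j\geq2$, testing the equation of order $j-1$ with $u^{(j-1)}$ gives $\|\nabla u^{(j-1)}\|_2^2\leq MY$, so the correction is $O(Y^{3/2})$. The initial values are those of $\bar u$. Gronwall's lemma and \eqref{ell} complete the induction.

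Finally, $u$ solves the homogeneous Navier--Stokes equations with the force $(1-\rho)u^{(1)}+\div(2(\mu-1)Du)$, which tends to $0$ in $L_\infty(H^{-1})$ as $|\Omega_0|\to0$. The energy estimate for $u-\bar u$ and interpolation give the last assertion.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:schauder}]
We use the Schauder estimate for the Stokes transmission problem (see \cite{ADN,DLX}). Suppose that $\div(2\mu D\tilde u+R)-\nabla\pi=F$ and $\div\tilde u=d$ in the unit disc, and that the interface is a $C^{i,\gamma}$ graph, $i\geq1$. Then on a smaller disc, with H\"older norms taken in each phase,
\begin{equation}\label{sch}
\|(\nabla\tilde u,\pi)\|_{C^{i-1,\gamma}}\leq C\bigl(\|(\nabla\tilde u,\pi)\|_{L_2}+\|(R,d)\|_{C^{i-1,\gamma}}+\|F\|_{C^{i-2,\gamma}}\bigr).
\end{equation}
For $i=1$ the last norm is that of $L_\infty$.

Apply \eqref{sch} to \eqref{hier} on nested discs between $B$ and $\frac34B$, by induction on $i\leq k$ and, for each $i$, on $j\leq k+1-i$. By Lemma \ref{l:mat}, the rescaled $C^{i-1,1/2}$ norms of $\nabla u^{(j)}$ and $P^{(j)}$ are at most $M_K\lambda^{-C/q}$, where $C$ depends only on $k$. Take $q\geq\max(C,1000)$. Then $u^{(1)}$ is bounded by $M_K$ in the rescaled $C^{k,1/2}$ norm.

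Now apply \eqref{sch} to $u-Gz$, with $R=(\mu-1)(G+{}^TG)$ and $F=\lambda\rho u^{(1)}$. After subtracting its mean, the $L_2$ norm of the pressure is controlled by the other terms. This gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:local}]
We rely on the following known result (see \cite[Sections 1--2]{SSZ} and \cite[Chapter 8]{PS}). For a compact $C^2$ interface and $4<q<\infty$, the two-phase Stokes system, with data in the momentum equation, the divergence and the stress jump, has maximal $L_q$ regularity. Consequently the nonlinear problem in Lagrangian coordinates is uniquely solvable for a short time, with velocity piecewise in $W^{2,1}_q$, for compatible data piecewise in $W^{2-2/q}_q$. The proof is by localization and applies on the torus, where there is no outer boundary. Coefficients depending smoothly on time are handled by freezing them.

Describe the initial patch as the image of a smooth reference patch by a $C^2$ diffeomorphism. The Lagrangian equations depend smoothly on this diffeomorphism. The compatibility conditions hold automatically, because $u=\bar u$ near $t=0$. By the implicit function theorem, the solution depends smoothly on the diffeomorphism on every compact interval of existence. This gives the stated continuity, since $W_q^{2-2/q}\subset C^1$.

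Suppose first that the diffeomorphism is smooth. Applying this smooth dependence to time translations, and to relabelings that preserve the reference interface (as in \cite{EM,PS}), we see that the interface stays smooth and that all material derivatives exist. The two lemmas above therefore apply.

Assume that $\int_0^T\|\nabla u\|_\infty dt\leq K$, so that the flow is bi-Lipschitz. Let $Y(t)$ be one plus the $C^{k,1/2}$ norm of the Lagrangian parametrization of the interface. By interpolation, Lemma \ref{l:schauder} applies with $G=0$ on discs whose radius is a small multiple of $Y^{-1/(k-1/2)}$. It gives
$$\dot Y\leq C'(1+\|\nabla u\|_\infty)\,Y,$$
where $C'$ depends on $K$, $M$ and the initial curve. Hence the interface stays bounded in $C^{k,1/2}$, and so do $u$ and $u^{(1)}$ in each phase.

For a $C^{k,1/2}$ initial curve, approximate it by smooth curves that are bounded in $C^{k,1/2}$ and converge in $C^2$. All these bounds pass to the limit, and so do the equations \eqref{hier}. This proves $k$-regularity and the Lipschitz continuity in time. The same bounds allow the solution to be continued whenever $\int\|\nabla u\|_\infty dt$ is finite.

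Lastly, if the interfaces are uniformly $C^{1,\gamma}$, then \eqref{sch} with $i=1$ and Lemma \ref{l:mat} bound $\|\nabla u\|_\infty$, and the solution can be continued.
\end{proof}

\end{document}
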